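\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,bottom=2cm,top=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\sR}{{}^*\RR}
\newcommand{\sZ}{{}^*\ZZ}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\slt}{{\mathfrak{sl}_2}}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Orthogonal exponentials for the disk]{Orthogonal sets of exponentials for the disk have at most five elements, with finitely many exceptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

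\begin{abstract}
Let $\Lambda\subseteq\RR^2$ be the set of frequencies of a family of mutually orthogonal exponentials on the unit disk. Fuglede conjectured that $|\Lambda|\le3$. We prove that $|\Lambda|\le5$ unless $\Lambda$ is congruent to one of finitely many sets. If $\Lambda$ is $R^\epsilon$-separated then it has at most $4$ elements in $[-R,R]^2$ for all large $R$, and at most $3$ for most $R$. The proofs rest on a lower bound for the transcendence degree of large zeros of the Bessel function $J_1$.
\end{abstract}

\maketitle

\noindent{\bf AMS Primary Classification:} 42B99

\section{Introduction}

\subsection{Orthogonal exponentials and spectral sets}
Let $\Omega\subseteq\RR^d$ be bounded and of positive measure.

\begin{definition}
We call $\Lambda\subseteq\RR^d$ \emph{orthogonal} for $\Omega$ if the functions $e^{2\pi i\lambda\cdot x}$, $\lambda\in\Lambda$, are pairwise orthogonal in $L^2(\Omega)$. If they can be chosen to form a basis, $\Omega$ is called \emph{spectral}.
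\end{definition}

Orthogonality means that $\widehat{\chi_\Omega}$ vanishes at every nonzero difference of two elements of $\Lambda$. Fuglede \cite{F74} proposed that the spectral sets are exactly the translational tiles. This is false in general \cite{T} and true for convex bodies \cite{LM}. For a domain that is not spectral, it remains to find out how large an orthogonal set can be.

\subsection{The case of the disk}
Let $r_1<r_2<\cdots$ be the positive zeros of $J_1(2\pi r)$. A planar set is orthogonal for the unit disk exactly when all its distances are among the $r_n$. Three-point examples abound. The distances among four points satisfy a polynomial equation, and Fuglede \cite{F74,F01} expected that no four-point example exists.

Every orthogonal set is finite \cite{F01,IR}. Iosevich and Jaming \cite{IJ} proved that $|\Lambda\cap[-R,R]^2|=O(R)$. Iosevich and Kolountzakis \cite{IK} proved that $|\Lambda|=O(t)$, where $t=t(\Lambda)$ is the least distance in $\Lambda$, and deduced the bound $O(R^{2/3})$. Zakharov \cite{Z} lowered this to $O_\epsilon(R^{3/5+\epsilon})$. Recently Binyamini, Kiro, Kozma and Pila \cite{BKKP} obtained $O_\epsilon(R^\epsilon)$ by o-minimal point counting.

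We replace these bounds by a number close to the conjectured one.

\begin{theorem}\label{th:main}
There is a constant $C_0$ such that $|\Lambda|\le5$ whenever $\Lambda\subseteq\RR^2$ is orthogonal for the unit disk and has two elements more than $C_0$ apart.

Consequently, up to congruence, only finitely many orthogonal sets have more than five elements.
\end{theorem}

For well separated sets we get closer still.

\begin{theorem}\label{th:sep}
Fix $0<\epsilon<1$.
\begin{itemize}
\item[(i)] If $R$ is large enough, every orthogonal set $\Lambda$ with $t(\Lambda)\ge R^\epsilon$ satisfies $|\Lambda\cap[-R,R]^2|\le4$.
\item[(ii)] Up to congruence, the number of four-point orthogonal sets with $\diam\Lambda\le R$ and $t(\Lambda)\ge(\diam\Lambda)^\epsilon$ is $o(\log\log R)$. Hence (i) holds with $3$ in place of $4$, except when $\log\log R$ lies in a set of density zero.
\end{itemize}
\end{theorem}

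We do not prove Fuglede's conjecture that $|\Lambda|\le 3$ always, and our compactness argument gives no value for $C_0$. The remark that closes \S\ref{sec:proof} shows that the asymptotic expansion of the $r_n$ is not enough to put $3$ in Theorem \ref{th:main}.

The main tool is Proposition \ref{pr:key}. Roughly, it says that large zeros of polynomially comparable size satisfy at most one independent algebraic relation, even if the coefficients may be large integers and a very small error is allowed. Its proof, in \S\ref{sec:key}, combines Runge's method \cite{Ru} with a functional transcendence statement of Ax--Schanuel type. Such a theorem for Bessel functions, and its use in this problem, are due to \cite{BKKP}. We need a version for differential forms, which we prove following ideas of Ax \cite{Ax}, Kolchin \cite{Ko} and \cite{BCFN}. The geometry in \S\ref{sec:far} builds on the thin-triangle and hyperbola arguments of \cite{IK}, the second of which goes back to Erd\H os \cite{E}. The use of multiple eigenvalues in Lemma \ref{lm:five} is in the spirit of \cite{LRS}.

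\section{Proof of the main theorems}\label{sec:proof}

\subsection{The zeros}
For $r=r_n$ write $m(r)=\frac n2+\frac18$, and put $\gamma=3/(16\pi^2)$. McMahon's expansion \cite[\S10.21]{DLMF} gives
\begin{equation}\label{asym}
m(r)=r+\frac{\gamma}{2r}+O(r^{-3}),\qquad r^2=m(r)^2-\gamma+O(r^{-2}).
\end{equation}
By Sturm comparison $r_{n+1}-r_n>\frac12$, and $r_1=0.6098\ldots$, so $0<m(r)-r<\frac1{60}$ for all zeros. It follows that
\begin{equation}\label{half}
\operatorname{dist}(r,\tfrac12\ZZ)>\tfrac1{10}
\end{equation}
for every zero $r$, and that any three distinct points of an orthogonal set satisfy
\begin{equation}\label{tri}
|a-b|+|b-c|-|a-c|\ge\tfrac18-\tfrac1{30}>\tfrac1{12}.
\end{equation}

\subsection{Scales}
We shall argue by contradiction from a sequence of orthogonal sets, which we treat as one set in an ultrapower $\sR$ of $\RR$. From now on a \emph{zero} is an element of the extension of $\{r_n\}$ to $\sR$, and $\Lambda\subseteq\sR^2$ is a finite set whose distances are zeros. Constants, including those in $O(\cdot)$, are ordinary real numbers, and $o(1)$ means infinitesimal.

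For positive $x,y\in\sR$ write $x\prec y$ if $(2+x)^n<y$ for every ordinary integer $n$. Write $x\asymp y$ if neither $x\prec y$ nor $y\prec x$. This is an equivalence relation, and $\prec$ orders its classes.

Given an infinite $\rho>0$, consider Robinson's field
$$
F=F_\rho=\{x:\ |x|\le\rho^n\text{ for some }n\}\big/\{x:\ |x|\le\rho^{-n}\text{ for all }n\},
$$
where $n$ runs over the ordinary integers. It is an ordered field containing $\RR$. Let $v(x)$ be the standard part of $-\log|x|/\log\rho$. Then $v$ is a real valuation on $F$, trivial on $\RR$, and $F$ is complete for it \cite{Lu}. Let $\mathcal Z\subseteq F$ be the image of the elements of $\sZ$ bounded by a power of $\rho$, and let $K=K_\rho$ be the field of fractions of $\mathcal Z$. Note that
\begin{equation}\label{int}
a\in\mathcal Z,\ v(a)>0\quad\Longrightarrow\quad a=0.
\end{equation}
If the diameter of $X\subseteq\Lambda$ is at most a power of $\rho$, we translate $X$ so that it contains the origin and view it in $F^2$. Distinct distances remain distinct there, and by \eqref{tri} no three points become collinear.

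\begin{proposition}\label{pr:key}
If $d_1,\ldots,d_s$ are distinct zeros with $d_j\asymp\rho$, then in $F_\rho$
$$
\td_K K(d_1,\ldots,d_s)\ge s-1.
$$
\end{proposition}

We postpone the proof to \S\ref{sec:key}. Linear relations are easier to deal with.

\begin{lemma}\label{lm:linear}
If the zeros $d_j$ are infinite, $c_j\in\QQ$ and $\sum c_jd_j^2=o(1)$, then $\sum c_j=0$.
\end{lemma}

\begin{proof}
We may assume that $c_j\in\ZZ$. By \eqref{asym}, $\gamma\sum c_j$ is infinitely close to $\sum c_jm(d_j)^2\in\frac1{64}\sZ$. But $\gamma$ is irrational.
\end{proof}

\subsection{Distant points}\label{sec:far}
We write $u\times u'$ for the determinant of two planar vectors.

\begin{lemma}\label{lm:far}
Let $a,b,y\in\Lambda$ with $0<r=|b-a|\prec R=|y-a|$, and let $u=(y-a)/R$. There is $k\in\frac12\sZ$ such that
$$
u\cdot(b-a)=k+O(r^2/R),\qquad |u\times(b-a)|=\sqrt{r^2-k^2}+O(r^3/R).
$$
Both $\sqrt{r^2-k^2}$ and $|u\times(b-a)|$ exceed $\frac15$.
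\end{lemma}

\begin{proof}
We have $|y-a|-|y-b|=u\cdot(b-a)+O(r^2/R)$. By \eqref{asym} we may take $k=m(|y-a|)-m(|y-b|)$. Then $|k|\le r+o(1)$, so $|k|<r-\frac1{10}$ by \eqref{half}. Hence $r^2-k^2>r/10>0.06$, and the rest follows.
\end{proof}

\begin{lemma}\label{lm:pairs}
There are no points $a\ne b$ and $y\ne z$ in $\Lambda$ with $\max\{|b-a|,|z-y|\}\prec|y-a|$.
\end{lemma}

\begin{proof}
Call the maximum $S$, and let $y-a=Ru$ with $|u|=1$. For $w=O(S)$,
$$
|Ru+w|=R+u\cdot w+\frac{(u\times w)^2}{2R}+O(S^3/R^2).
$$
Together with \eqref{asym} this gives
\begin{multline*}
m(|y-a|)-m(|y-b|)-m(|z-a|)+m(|z-b|)\\
=-\frac{(u\times(b-a))\,(u\times(z-y))}{R}+O(S^3/R^2).
\end{multline*}
By Lemma \ref{lm:far} the numerator has absolute value between $\frac1{25}$ and $S^2$. So the right side is a nonzero infinitesimal, whereas the left side is in $\frac12\sZ$.
\end{proof}

\begin{lemma}\label{lm:directions}
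Let $a,b,y,z\in\Lambda$ be distinct, with $r=|b-a|\prec|y-a|\le|z-a|$. The unit vectors $u,u'$ in the directions of $y-a$ and $z-a$ satisfy $|u\times u'|\ge cr^{-2}$, for a constant $c>0$. In particular $y$ and $z$ are not both equidistant from $a$ and $b$.
\end{lemma}

\begin{proof}
Let $R=|y-a|$ and choose coordinates with $b-a=(r,0)$. By Lemma \ref{lm:far}, $u$ and $u'$ are within $O(r^2/R)$ of unit vectors
$$
u_0=r^{-1}\big(k,\pm\sqrt{r^2-k^2}\big),\qquad u_0'=r^{-1}\big(k',\pm\sqrt{r^2-k'^2}\big),\qquad k,k'\in\tfrac12\sZ.
$$
If $|k|\ne|k'|$, the lines spanned by $u_0,u_0'$ make an angle of at least $1/(2r)$. If $|k|=|k'|$ and $u_0'\ne\pm u_0$, then $k\ne0$ and $|u_0\times u_0'|=2|k|\sqrt{r^2-k^2}/r^2\ge1/(5r^2)$. In both cases we are done.

Suppose that $u_0'=\pm u_0$. Then $y$ is within $O(r^2)$ of the line $az$. By Lemma \ref{lm:pairs}, $|y-z|\succ r$. So all sides of the triangle $ayz$ are $\succ r$, and each exceeds its projection on that line by $o(1)$. This contradicts \eqref{tri}.

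Finally, if $y$ and $z$ were both equidistant from $a$ and $b$, we would have $u\times u'=O(r/R)$.
\end{proof}

\begin{corollary}\label{cor:far}
Let $a\in X\subseteq\Lambda$, where $|X|\ge2$ and $\diam X$ is at most a power of $\rho$. Let $z_1,z_2,\ldots$ be distinct points of $\Lambda$ with $|z_j-a|\succ\rho$, and let $u_j$ be the unit vector in the direction of $z_j-a$. Then, in $F_\rho^2$, the $u_j$ are pairwise non-parallel, and every nonzero $w\in X-X$ satisfies
$$
u_j\cdot w\in K,\qquad u_j\times w\ne0.
$$
If there are at least two points $z_j$, and $\sigma=u_1\cdot u_2$, then
\begin{equation}\label{sigma}
|w|^2=\frac{k_1^2+k_2^2-2\sigma k_1k_2}{1-\sigma^2}\in K(\sigma),\qquad\text{where }k_j=u_j\cdot w.
\end{equation}
\end{corollary}

\begin{proof}
The first claim follows from Lemma \ref{lm:directions}. The errors in Lemma \ref{lm:far} vanish in $F$, so $u_j\cdot w\in\frac12\mathcal Z$. By \eqref{half} this is not $\pm|w|$, so $u_j\times w\neq0$. The formula \eqref{sigma} holds for any two non-parallel unit vectors.
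\end{proof}

\begin{lemma}\label{lm:finite}
If three points of $\Lambda$ are at finite distances from each other, then $\diam\Lambda$ is finite.
\end{lemma}

\begin{proof}
After a rigid motion the points are $0,b_1,b_2$, with $b_1,b_2\in\RR^2$ linearly independent. Suppose that $y\in\Lambda$ has infinite norm. Write $m=m(|y|)$ and $m(|y-b_i|)=m+k_i$, so that $k_i\in\frac12\ZZ$. By \eqref{asym},
$$
|b_i|^2-2y\cdot b_i=2k_im+k_i^2+O(m^{-2}),\qquad i=1,2.
$$
Hence $y=mu+w+O(m^{-2})$ with $u,w\in\RR^2$, and
$$
m^2-\gamma+o(1)=|y|^2=|u|^2m^2+2(u\cdot w)m+|w|^2+o(1).
$$
Since $m$ is infinite this forces $|w|^2=-\gamma<0$.
\end{proof}

\subsection{Sets with a single scale}
Call $X\subseteq\Lambda$ \emph{uniform of scale $\rho$} if $\rho$ is infinite and all distances in $X$ are $\asymp\rho$. For such $X$ we work in $F_\rho$. Let $d_1,\ldots,d_s$ be the \emph{distinct} distances in $X$, let $\tau=(d_1^2,\ldots,d_s^2)$, and define $k(a,b)$ by $|a-b|=d_{k(a,b)}$. For $T=(T_1,\ldots,T_s)$ consider the quadratic form
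$$
G(T)(w)=-\sum_{a,b\in X,\ a\ne b}T_{k(a,b)}\,w_aw_b\qquad\text{on the space }\Big\{w:\ \sum_{a\in X}w_a=0\Big\}.
$$
We identify it with a self-adjoint operator. The map $G$ is linear, injective and defined over $\QQ$, and it sends $\one=(1,\ldots,1)$ to the identity. So $\Delta(T)=\det G(T)\in\QQ[T]$ is homogeneous of degree $|X|-1$, with $\Delta(\one)=1$. Moreover
$$
G(\tau)(w)=2\Big|\sum w_aa\Big|^2,
$$
which has rank $2$ when $|X|\ge3$. Conversely, if $T$ is real and $G(T)$ is positive semidefinite of rank $j$, then the $T_{k(a,b)}$ are the squared distances of $|X|$ points of $\RR^j$, not necessarily distinct. We write $e_1,\ldots,e_s$ for the coordinate vectors in $T$-space.

If $\Lambda$ has a point at distance $\succ\rho$ from $X$, in the direction $u$, then by Corollary \ref{cor:far} the form $G_0(w)=2(\sum w_a\,u\cdot a)^2$ is defined over $K$, and
\begin{equation}\label{rank1}
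\operatorname{rank}\,(G(\tau)-G_0)\le1.
\end{equation}

Suppose now that $|X|\ge4$. Then $\Delta(\tau)=0$. By Proposition \ref{pr:key}, the ideal of polynomials vanishing at $\tau$ has height one, both in $\QQ[T]$ and in $K[T]$. In each ring it is therefore generated by an irreducible factor of $\Delta$, which is homogeneous. We write $P$ for the generator in $\QQ[T]$, normalized by $P(\one)=1$. By Lemma \ref{lm:linear}, $\deg P\ge2$.

\begin{lemma}\label{lm:fourfar}
If $X$ is uniform of scale $\rho$ and $|X|=4$, then no point of $\Lambda$ is at distance $\succ\rho$ from $X$.
\end{lemma}

\begin{proof}
Otherwise, by \eqref{rank1}, the $2\times2$ minors of $G(T)-G_0$ in a rational basis are polynomials over $K$ vanishing at $\tau$. They are multiples of a homogeneous polynomial vanishing at $\tau$, so they vanish at $\lambda\tau$ for all $\lambda\in F$. The coefficients of $\lambda^2$ show that $G(\tau)$ has rank at most $1$, which is false.
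\end{proof}

\begin{lemma}\label{lm:five}
There is no uniform set of five points.
\end{lemma}

\begin{proof}
For such a set $X$ the operator $G(\tau)$ has corank $2$, so $\Delta$ and its gradient vanish at $\tau$. The gradient of $P$ does not vanish there, for reasons of degree. Hence $P^2$ divides $\Delta$. As $\deg\Delta=4$ and $\deg P\ge2$, we get $\Delta=P^2$. Also $s\ge2$, because $P$ is homogeneous, irreducible and not linear.

Fix $k$, and let $\Gamma$ be the graph of the pairs at distance $d_k$. The real operator $G(e_k)$ is not scalar, and its characteristic polynomial $P(e_k-\lambda\one)^2$ is a square. So its eigenvalues are $\lambda,\lambda,\mu,\mu$ with $\lambda<\mu$. Both $G(e_k-\lambda\one)$ and $G(\mu\one-e_k)$ are positive semidefinite of rank $2$. They give two planar configurations of five points. The squared distances on the edges and non-edges of $\Gamma$ are $1-\lambda$ and $-\lambda$ in the first, and $\mu-1$ and $\mu$ in the second. In particular $\lambda\le0$ and $\mu\ge1$.

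If $\lambda=0$ and $\mu=1$, then both $\Gamma$ and its complement are disjoint unions of complete graphs, since being at distance zero is an equivalence relation. One of the two graphs is connected, hence complete, which contradicts $s\ge2$. So one configuration consists of five distinct points with two distances. The only such planar set is the regular pentagon \cite{EF}. Thus $\Gamma$ is a $5$-cycle.

This holds for every $k$, so $s=2$ and $X$ is itself a regular pentagon. Its distances are $d$ and $\phi d$, where $\phi=(1+\sqrt5)/2$. Put $m=m(d)$ and $m'=m(\phi d)$. By \eqref{asym},
$$
m'^2-mm'-m^2=(m'-\phi m)(m'+m/\phi)=\Big(-\frac\gamma{2d}+O(d^{-3})\Big)\big(\sqrt5\,d+o(1)\big)=-\frac{\sqrt5\,\gamma}2+o(1).
$$
The left side is in $\frac1{64}\sZ$, while $\sqrt5\,\gamma$ is irrational.
\end{proof}

\begin{lemma}\label{lm:four}
In a uniform set of four points, each $d_k$ is algebraic over the field generated by the $d_j$, $j\ne k$.
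\end{lemma}

\begin{proof}
If not, $P$ does not involve $T_k$, and so $\Delta(\tau+\lambda e_k)=0$ for all $\lambda$. Let $w$ span the kernel of $G(\tau)$. No coordinate of $w$ vanishes, since no three points are collinear. In a basis ending with $w$ the two forms have matrices
$$
G(\tau)=\begin{pmatrix}H&0\\0&0\end{pmatrix},\qquad G(e_k)=\begin{pmatrix}*&z\\z^{\top}&c\end{pmatrix},
$$
with $H$ positive definite. The coefficient of $\lambda$ in the determinant gives $c=0$. That of $\lambda^2$ then gives $z^\top H^{-1}z=0$, so $z=0$. Thus $G(e_k)w=0$.

If the kernel of $G(e_k)$ is a line, we may take $w$ rational. Then $G(T)(w)$ is a rational linear form in $T$ that vanishes at $\tau$ and not at $\one$, contrary to Lemma \ref{lm:linear}.

Otherwise $G(e_k)$ has rank $1$. It takes a positive value, so it is positive semidefinite and comes from points on a line with distances $0$ and $1$. Hence the pairs at distance $d_k$ form a complete bipartite graph, and $w$ sums to zero on each of its parts. Each part must then have two points. So $X$ is a rhombus, and the relation $\sum w_aa=0$ says that its diagonals are parallel, which is absurd.
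\end{proof}

\begin{lemma}\label{lm:share}
Let $X,X'$ be uniform of scale $\rho$, and suppose that the distinct distances of $X'$ are algebraically dependent over $K$. If a distance $d$ of $X$ is algebraic over the field generated by $K$ and the distances of $X$ different from $d$, then $d$ is a distance of $X'$.
\end{lemma}

\begin{proof}
Suppose not, and let $X$ and $X'$ have $s$ distinct distances between them. Deleting $d$ does not change their transcendence degree over $K$, and it leaves $s-1$ dependent numbers. This contradicts Proposition \ref{pr:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sep}]
A sequence of counterexamples to (i), with $R\to\infty$, would give a uniform set of five points, contrary to Lemma \ref{lm:five}.

By Lemmas \ref{lm:four} and \ref{lm:share}, two uniform four-point sets of the same scale have the same distances. (The proof of Lemma \ref{lm:share} does not need them to lie in a common $\Lambda$.) Fix $B>1$. It follows that, for all large $R$, the sets in (ii) whose diameter lies in $[R,R^B]$ all have the same distances. They therefore fall into at most $6^6$ congruence classes. The number of classes with diameter at most $R$ is thus at most $O_{B,\epsilon}(1)+6^6\log\log R/\log B$, and $B$ is arbitrary.

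For the last claim, let $R\ge3$. An $R^\epsilon$-separated four-point set in $[-R,R]^2$ of diameter $\delta$ has $t\ge\delta^{\epsilon/2}$ and $\delta/3\le R\le\delta^{1/\epsilon}$. So each class counted in (ii), with $\epsilon/2$ in place of $\epsilon$, spoils only an interval of values of $\log\log R$ of length $O_\epsilon(1)$.
\end{proof}

\subsection{Six points}
We now prove Theorem \ref{th:main}. Its second statement follows from the first: orthogonal sets of diameter at most $C_0$ have bounded size, and only finitely many distances are available to them.

If the first statement fails, there is a set $\Lambda=\{a_1,\ldots,a_6\}\subseteq\sR^2$ of infinite diameter whose distances are zeros. Number the points so that $a_1,a_2$ is a closest pair and the numbers $\rho_j=|a_j-a_1|$ are nondecreasing. Let $u_j=(a_j-a_1)/\rho_j$. Then
$$
|a_i-a_j|\asymp\rho_j\qquad(i<j).
$$
Indeed $\rho_2\le|a_i-a_j|\le2\rho_j$, and if $|a_i-a_j|\prec\rho_j$ the pairs $a_1,a_2$ and $a_j,a_i$ violate Lemma \ref{lm:pairs}. By Lemma \ref{lm:finite}, $\rho_3$ is infinite.

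\medskip
\noindent{\bf Case 1: $\rho_3\asymp\rho_4$.}
If $\rho_5\asymp\rho_4$, then $\{a_1,a_3,a_4,a_5\}$ is uniform, and $a_6$ contradicts Lemma \ref{lm:fourfar} or Lemma \ref{lm:five}. So $\rho_4\prec\rho_5$. Lemma \ref{lm:fourfar}, applied to $\{a_1,a_2,a_3,a_4\}$, now gives $\rho_2\prec\rho_3$.

Work in $F_{\rho_3}$. Consider the five segments joining $a_1,\ldots,a_4$, other than $a_1a_2$, and let $s$ be the number of their distinct lengths. By the last statement of Lemma \ref{lm:directions}, $s\ge2$. By \eqref{sigma} the squared lengths lie in $K(\sigma)$, where $\sigma=u_5\cdot u_6$. Proposition \ref{pr:key} shows that $s=2$ and that $\sigma$ is transcendental over $K$.

Hence in \eqref{sigma} the length of $w$ determines $k_1^2+k_2^2$ and $k_1k_2$. It therefore determines $w$ up to sign and at most two choices. Three of our five segments have the same length, so two of them are equal as vectors in $F^2$, up to sign. These two have no common endpoint, as no three points are collinear. Thus $a_3-a_i=\pm(a_4-a_j)$ in $F^2$, with $\{i,j\}=\{1,2\}$. This gives $u_3\times u_4=O(\rho_2/\rho_3)$ in $\sR$, contrary to Lemma \ref{lm:directions}.

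\medskip
\noindent{\bf Case 2: $\rho_3\prec\rho_4$.}
We first find the shape of the triangle $a_1a_2a_3$, working in $F_{\rho_3}$. Let $H$ be the Gram matrix of $a_2-a_1$ and $a_3-a_1$. By Corollary \ref{cor:far} the vectors
$$
\xi_j=\big(u_j\cdot(a_2-a_1),\ u_j\cdot(a_3-a_1)\big)\in K^2,\qquad j=4,5,6,
$$
are pairwise non-parallel. They satisfy $\xi_jH^{-1}\xi_j^\top=|u_j|^2=1$. This is a nonsingular linear system for the three entries of $H^{-1}$, so $H$ is defined over $K$. By Proposition \ref{pr:key}, all sides of the triangle that are $\asymp\rho_3$ have the same length.

The triangle is not equilateral. If it were, with side $d$, and $\xi_4=(k,l)\in(\frac12\mathcal Z)^2$, we would have $d^2=\frac43(k^2-kl+l^2)$ in $F$. By \eqref{asym} this would make $\gamma$ rational. Hence
$$
\rho_2\prec\rho_3=|a_3-a_1|=|a_3-a_2|.
$$

For $x\in\{a_4,a_5,a_6\}$ and $i=1,2,3$ put $\ell_i(x)=|x-a_i|$. We claim that
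\begin{equation}\label{column}
0<|\ell_1(x)-\ell_2(x)|\le\rho_2,\qquad \rho_2\prec|\ell_3(x)-\ell_1(x)|\le\rho_3.
\end{equation}
The first difference is nonzero by Lemma \ref{lm:directions}, since $a_3$ is already equidistant from $a_1$ and $a_2$. For the second, take coordinates with $a_2-a_1=(\rho_2,0)$ and $a_3-a_1=(\rho_2/2,h)$, where $h\ge\rho_3/2$. By Lemma \ref{lm:far}, the unit vector $u$ in the direction of $x-a_1$ has second coordinate at least $1/(5\rho_2)$ in absolute value. So
$$
|\ell_3(x)-\ell_1(x)|=|u\cdot(a_3-a_1)|+o(1)\ge\frac{\rho_3}{10\rho_2}-\rho_2\succ\rho_2 .
$$
This proves \eqref{column}. In particular $\ell_1(x),\ell_2(x),\ell_3(x)$ are distinct.

Now pass to $F_{\rho_4}$. Let $Y$ be the set of $a_j$ with $\rho_j\asymp\rho_4$. The three sets $X_i=\{a_i\}\cup Y$, $i=1,2,3$, are uniform of scale $\rho_4$.

\smallskip
\emph{Suppose that $|Y|=1$.} By \eqref{sigma} the squares of the three distinct zeros $\ell_i(a_4)$ lie in $K(u_5\cdot u_6)$. This contradicts Proposition \ref{pr:key}.

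\smallskip
\emph{Suppose that $Y=\{x,y\}$.} Then $a_6$ is at distance $\succ\rho_4$. For each triangle $X_j$, the polynomial $\det(G(T)-G_0)\in K[T]$ has top-degree part $\Delta\ne0$, and it vanishes at $\tau$ by \eqref{rank1}. So the distinct distances of $X_j$ are algebraically dependent over $K$.

Choose $i$ with $\ell_i(x)\ne|x-y|$. Put $\alpha=u_6\times(a_i-x)$ and $\beta=u_6\times(y-x)$. By Corollary \ref{cor:far}, $\beta\ne0$ and
$$
\ell_i(x)^2-\alpha^2,\qquad |x-y|^2-\beta^2,\qquad \ell_i(y)^2-(\alpha-\beta)^2
$$
lie in $K$. If $\ell_i(y)\ne\ell_i(x)$, it follows that $\ell_i(x)$ is algebraic over $K(|x-y|,\ell_i(y))$. If $\ell_i(y)=\ell_i(x)$, then $2\alpha\beta-\beta^2\in K$, and $\ell_i(x)$ is algebraic over $K(|x-y|)$. In either case Lemma \ref{lm:share} shows that $\ell_i(x)$ is a distance of every $X_j$. So $\ell_j(y)=\ell_i(x)$ for both $j\ne i$, contrary to \eqref{column}.

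\smallskip
\emph{Suppose that $|Y|=3$.} Arrange the numbers $\ell_i(x)$, $x\in Y$, in an array with rows $i$ and columns $x$. Call a number a \emph{side} if it is a distance in $Y$. By Lemmas \ref{lm:four} and \ref{lm:share}, an entry that is not a side occurs in every row.

Assume first that all entries are sides. Then all columns consist of the same three numbers. By \eqref{column}, $\ell_3(x)$ is the one that differs from both others by more than $\rho_2$, so it does not depend on $x$. Two of the three columns are then identical. But two distinct points cannot have the same distances to three non-collinear points.

So some entry $\ell$ is not a side. It occurs in every row, necessarily in different columns, and we can write $Y=\{x,y,z\}$ with
$$
\ell=\ell_1(x)=\ell_2(y)=\ell_3(z).
$$
By \eqref{column}, the entries $\ell_2(x),\ell_1(y)$ differ from $\ell$ by a nonzero amount that is at most $\rho_2$. The entries $\ell_3(x),\ell_3(y),\ell_1(z),\ell_2(z)$ differ from $\ell$ by an amount $\succ\rho_2$. Hence $\ell_2(x)$ is missing from row $3$, $\ell_1(z)$ from row $2$, and $\ell_2(z)$ from row $1$. These three distinct numbers are therefore the three sides. So all six distances among $a_1,x,y,z$ equal $\ell+O(\rho_3)$. Dividing by $\ell$ and taking standard parts, we obtain four points of $\RR^2$ at mutual distance $1$. This contradiction completes the proof of Theorem \ref{th:main}. \qed

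\begin{remark}
The proofs use only \eqref{half}, \eqref{tri} and the full asymptotic expansion of the $r_n$, and these do not exclude large four-point sets. An isosceles trapezoid with diagonals $r_{j+1}$, legs $r_j$ and one base $r_l$ has other base $(r_{j+1}^2-r_j^2)/r_l$. For a given large $n$ we can bring this within $e^{-n}$ of $r_n$, by taking $j,l$ large with $j/l$ close to $r_n$. Replace $r_n$ by this number, and repeat for a sufficiently sparse sequence of $n$. The new sequence has the same expansion and admits four-point sets with arbitrarily large least distance.
\end{remark}

\section{Proof of Proposition \ref{pr:key}}\label{sec:key}

The phase function of $J_1$, increased by $3\pi/4$, takes the value $2\pi m(r_n)$ at $2\pi r_n$. It has an asymptotic series
$$
\theta(X)=X+\frac3{8X}+\cdots\in X\,\QQ[[X^{-2}]],
$$
which satisfies Kummer's equation
$$
\theta'''=\Psi(X,\theta',\theta''),\qquad \Psi(x,p,q)=\frac{3q^2}{2p}+2p\Big(1-\frac3{4x^2}-p^2\Big);
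$$
see \cite[\S10.18]{DLMF}. Put $x_j=2\pi d_j\in F$. Since $v(x_j)<0$, the series
$$
y_j=\theta(x_j),\qquad p_j=\theta'(x_j),\qquad q_j=\theta''(x_j)
$$
converge in $F$. The error bounds for the truncations of $\theta$ show that
\begin{equation}\label{phase}
y_j=2\pi m(d_j)\in\pi K.
\end{equation}
Let $L_0$ be the field generated over $\QQ$ by all $x_j,y_j,p_j,q_j$. In the space $\Omega^1_{L_0/\QQ}$ of K\"ahler differentials consider the $3s$ forms
\begin{equation}\label{forms}
dy_j-p_j\,dx_j,\qquad dp_j-q_j\,dx_j,\qquad dq_j-\Psi(x_j,p_j,q_j)\,dx_j.
\end{equation}
Let $h$ be the dimension of their span. In characteristic zero $h$ does not change when $L_0$ is enlarged.

\subsection{Runge's method}

\begin{lemma}\label{lm:runge}
Let $a_1,\ldots,a_k\in\mathcal Z$ be algebraically independent over $\QQ$, where $k\ge0$. Let $L=L_0(a_1,\ldots,a_k)$ and $n=\td_\QQ L$. Then $\max\{k,1\}\le n-h$.
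\end{lemma}

\begin{proof}
For a large integer $M$ the elements
$$
1/x_j,\quad y_j-x_j,\quad p_j-1,\quad q_j,\quad a_i/x_1^M
$$
have positive valuation and generate $L$. List them as $u=(u_1,\ldots,u_N)$. Evaluation at $u$ is a homomorphism from $S=\QQ[[U_1,\ldots,U_N]]$ to $F$. Let $\mathfrak p$ be its kernel, $\mathfrak m$ the maximal ideal of $S$, and $\delta=\dim S/\mathfrak p$. Since $1/x_1\ne0$ we have $\mathfrak p\ne\mathfrak m$, so $\delta\ge1$.

The gradients at $u$ of the polynomials in $\mathfrak p$ span a subspace of $L^N$ of dimension $N-n$, with quotient $\Omega^1_{L/\QQ}$. The ideal $\mathfrak p$ also contains the relations that express $y_j-x_j$, $p_j-1$ and $q_j$ as power series in $1/x_j$. Their gradients map to the forms \eqref{forms}. So $\mathfrak p$ has $N-n+h$ elements with linearly independent gradients at $u$. These are linearly independent in $\mathfrak pS_{\mathfrak p}/\mathfrak p^2S_{\mathfrak p}$. As $S_{\mathfrak p}$ is regular, $\mathfrak p$ has height at least $N-n+h$. Hence $\delta\le n-h$.

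It remains to show that $k\le\delta$. Fix an integer $B$ with $B\min_iv(u_i)>M|v(x_1)|$. If $Q$ is a rational polynomial in $k$ variables of degree at most $g$, where $g\ge1$, then $x_1^{-Mg}Q(a)=\widetilde Q(u)$ for a polynomial $\widetilde Q\in S$ that depends linearly on $Q$. If $\widetilde Q\in\mathfrak p+\mathfrak m^{Bg}$, then $v(Q(a))>0$. Clearing denominators and using \eqref{int} we get $Q(a)=0$, so $Q=0$. Therefore, by the Hilbert--Samuel theorem,
$$
\binom{g+k}{k}\le\dim_\QQ S/(\mathfrak p+\mathfrak m^{Bg})=O(g^\delta).
$$
Letting $g\to\infty$ gives $k\le\delta$.
\end{proof}

\subsection{Independence of the forms}
The next lemma is a relative of \cite[Theorems 1.4 and 3.1]{BKKP}. We use the classical fact that the Riccati equation
\begin{equation}\label{riccati}
\frac{du}{dx}+\frac{u^2}x+x=0
\end{equation}
has no solution algebraic over $C(x)$, for any field $C$ of characteristic zero. It is the equation for $xZ'/Z$, where $Z$ solves Bessel's equation of order $0$, and the differential Galois group of the latter is $\mathrm{SL}_2$ \cite{Ko}.

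\begin{lemma}\label{lm:ax}
Let $L$ be a countable field of characteristic zero, with a derivation $\partial$ whose field of constants is $C$. Let $x_j,y_j,p_j,q_j\in L$, $1\le j\le s$, satisfy $\partial x_j\ne0$, $p_j\ne0$, and $x_j\ne\pm x_l$ for $j\ne l$. If $\partial$ annihilates the forms \eqref{forms}, then they are linearly independent in $\Omega^1_{L/C}$.
\end{lemma}

\begin{proof}
A linear relation persists when the differential field is enlarged. So we may assume that $L$ and $C$ are algebraically closed, and that there are $E_j\in L^\times$ with $\partial E_j=iE_j\,\partial y_j$. We regard $C$ as a subfield of $\CC$. Omitting the index $j$, put
$$
f_\pm=\sqrt{x/p}\;E^{\pm1},\qquad \lambda_\pm=\frac1{2x}-\frac q{2p}\pm ip,
$$
$$
g=\begin{pmatrix}\lambda_+f_+/x&\lambda_-f_-/x\\-f_+&-f_-\end{pmatrix},\qquad A(x)=\begin{pmatrix}0&1/x\\-x&0\end{pmatrix}.
$$
With $'=\partial/\partial x$ we have $f_\pm'=\lambda_\pm f_\pm$, and the definition of $\Psi$ gives $f_\pm''-f_\pm'/x+f_\pm=0$. Hence $g'=A(x)g$. Also $\det g=-2i$. Define
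$$
\Theta_j=g_j^{-1}\big(dg_j-A(x_j)g_j\,dx_j\big)\in\slt\otimes\Omega^1_{L/C},\qquad \eta_j=\frac{dE_j}{E_j}-i\,dy_j.
$$
By the chain rule, the entries of $\Theta_j$ are linear combinations of $\eta_j$ and the forms \eqref{forms}. So it suffices to prove that the $3s$ components of the $\Theta_j$ are linearly independent modulo the span of the $\eta_j$.

\smallskip
\emph{Step 1: a Lie algebra.} The derivation $\partial$ annihilates $\Theta_j$ and $\eta_j$, and
\begin{equation}\label{mc}
d\Theta_j=-\Theta_j\wedge\Theta_j,\qquad d\eta_j=0.
\end{equation}
By Cartan's formula their Lie derivatives along $\partial$ vanish. The space of $L$-linear relations among their components is therefore stable under applying $\partial$ to the coefficients. So its reduced echelon basis has coefficients in $C$.

These constant relations cut out a subspace $\mathfrak h\subseteq\slt(C)^s\oplus C^s$. The values of $(\Theta,\eta)$ on the $C$-derivations of $L$ are exactly the elements of $L\otimes\mathfrak h$. Applying $d$ to a constant relation and using \eqref{mc}, we see that the relation vanishes on $[\mathfrak h,\mathfrak h]$. Thus $\mathfrak h$ is a Lie subalgebra.

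It is enough to show that $\mathfrak h$ projects onto $\slt^s$. For then $\mathfrak h\supseteq[\mathfrak h,\mathfrak h]=\slt^s\oplus0$, and no relation involves the $\Theta_j$. By the Goursat--Ribet lemma \cite{Ri}, a subalgebra of $\slt^s$ that projects onto each factor and each pair of factors is all of $\slt^s$. Note that multiplying $g_j$ on the right by an element of $\mathrm{SL}_2(C)$ conjugates $\Theta_j$.

\smallskip
\emph{Step 2: one factor.} A proper subalgebra of $\slt(C)$ is conjugate to one that is upper triangular. So if $\mathfrak h$ does not project onto the $j$th factor, we may assume that the lower left entry of $\Theta_j$ vanishes. Let $(f,\tilde f)$ be the first column of $g_j$. Then $f\ne0$, since $f'=\tilde f/x_j$. The vanishing of that entry says that $u=\tilde f/f$ satisfies $du+(u^2/x_j+x_j)\,dx_j=0$. Hence $u$ is algebraic over $C(x_j)$ and solves \eqref{riccati}, which is impossible.

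\smallskip
\emph{Step 3: two factors.} Suppose that the projection to the first two factors is not onto. By Step 2 its image is the graph of an automorphism of $\slt(C)$. Every such automorphism is inner, so we may assume that $\Theta_1=\Theta_2$. Then $V=g_1g_2^{-1}\in\mathrm{SL}_2(L)$ satisfies
\begin{equation}\label{gauge}
dV=A(x_1)V\,dx_1-VA(x_2)\,dx_2.
\end{equation}
Its entries are therefore algebraic over $C(x_1,x_2)$. If $x_1,x_2$ were algebraically independent, $V_{21}/V_{11}$ would be an algebraic solution of \eqref{riccati} in $x_1$, over the constant field $C(x_2)$. So they are dependent, and we may regard $x_1,x_2$ and the entries of $V$ as meromorphic functions on a compact connected Riemann surface. By \eqref{gauge}, locally
$$
V=W_1(x_1)\,B\,W_2(x_2)^{-1},
$$
where $W_1,W_2$ are any fundamental matrices of $W'=AW$ and $B$ is constant and invertible. The columns of $W_1,W_2$ have the form $(Z,xZ')$, with $Z$ a Bessel function of order $0$.

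Near $x=0$ these matrices and their inverses grow at most logarithmically. So $V$ is holomorphic wherever $x_1$ and $x_2$ are finite.

Next consider a pole of $x_1$ or $x_2$. Approach it along a ray, in a local coordinate, on which each of $x_1$, $x_2$, $x_1\pm x_2$ that has a pole is comparable in size to its imaginary part. By Hankel's expansions \cite[\S10.17]{DLMF}, if $x_j$ has a pole we can choose
$$
W_j(x_j)=\diag(x_j^{-1/2},x_j^{1/2})\;N_j\;\diag(e^{ix_j},e^{-ix_j}),
$$
with $N_j$ and $N_j^{-1}$ bounded on the ray. One column then grows faster than any power of the local coordinate. Since $V$ and $V^{-1}$ are meromorphic, both $x_1$ and $x_2$ must have a pole. For the same reason the matrix
$$
\diag(e^{ix_1},e^{-ix_1})\;B\;\diag(e^{-ix_2},e^{ix_2})
$$
has polynomial growth. Each of its entries is a constant times $e^{i(\pm x_1\pm x_2)}$, so it is either bounded or grows faster than any power. Hence all entries are bounded. As $B$ is invertible, both its diagonal entries or both its off-diagonal entries are nonzero. It follows that $x_1-x_2$ or $x_1+x_2$ is holomorphic at the point, and so $x_2/x_1\to\pm1$. We also get
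$$
V_{11}=O(|x_2/x_1|^{1/2})=O(1),\qquad V_{12}=O(|x_1x_2|^{-1/2})\to0.
$$

Thus $V_{11}$ and $V_{12}$ have no poles, and $V_{12}$ vanishes at the poles of $x_1$. So $V_{12}=0$, $V_{11}$ is constant, and $V_{22}=1/V_{11}$. The upper right entry of \eqref{gauge} now reads
$$
\frac{dx_1}{x_1}=V_{11}^2\,\frac{dx_2}{x_2}.
$$
Residues at a pole give $V_{11}^2=1$. Hence $x_2/x_1$ is constant, equal to $\pm1$, contrary to the hypothesis.
\end{proof}

\subsection{Conclusion}
We first show that $h=3s$, by induction on $s$, the case $s=0$ being empty. Lemma \ref{lm:runge} with $k=0$ says that the forms \eqref{forms} do not span $\Omega^1_{L_0/\QQ}$. So some nonzero derivation $\partial$ of $L_0$ annihilates them. Let $C$ be its field of constants and let $J=\{j:\partial x_j\ne0\}$. For $j\notin J$, all of $x_j,y_j,p_j,q_j$ lie in $C$. Hence $J$ is not empty, and the forms with $j\notin J$ vanish in $\Omega^1_{L_0/C}$. By Lemma \ref{lm:ax} the forms with $j\in J$ are linearly independent there. A linear relation in $\Omega^1_{L_0/\QQ}$ can therefore involve only indices outside $J$, and it is trivial by induction.

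Finally, $K$ has a transcendence basis over $\QQ$ contained in $\mathcal Z$. For a large enough finite part $a_1,\ldots,a_k$ of it, Lemma \ref{lm:runge} gives
$$
\td_K KL_0=\td_{\QQ(a_1,\ldots,a_k)}L=n-k\ge3s.
$$
By \eqref{phase}, $KL_0$ is contained in the field generated over $K(d_1,\ldots,d_s)$ by the $2s+1$ elements $\pi,p_j,q_j$. Hence $\td_KK(d_1,\ldots,d_s)\ge s-1$. \qed

\end{document}
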